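\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Gnh}{G_{n,1/2}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{A proof of the Zigzag Conjecture\\ for the chromatic number of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be the standard estimate for the independence number of $\Gnh$, and let $n^\theta$ be the expected number of independent sets of size $\alpha$. The Zigzag Conjecture predicts that the distribution of the chromatic number $\chi(\Gnh)$ has width $n^{\max(\theta,1-\theta)/2+o(1)}$. We prove both the upper and the lower bound in this conjecture, along the full sequence of integers and with a power of $\ln n$ in place of $n^{o(1)}$. We also locate the $(\alpha-1)$-bounded chromatic number to within $n^{1-\theta+o(1)}$ for all $n$, improving the error $O(n^{0.99})$ obtained by Heckel and Panagiotou for $\theta>0.1$. When $\theta$ stays in a compact subinterval of $(2/3,1)$, we show that $\chi(\Gnh)$ is asymptotically normal.

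The main step is to approximate the chromatic number, with an error much smaller than its fluctuations, in terms of a weighted count of families of disjoint independent sets of sizes $\alpha$ and $\alpha-1$.
\end{abstract}

\section{Introduction}

The random graph $G_{n,p}$ has vertex set $[n]$, and each pair of vertices forms an edge independently with probability $p$. A \emph{$k$-colouring} of a graph $G$ is an unordered partition of its vertices into $k$ non-empty independent sets. It is \emph{$t$-bounded} if these sets have size at most $t$. The least $k$ for which a $k$-colouring exists is the chromatic number $\chi(G)$, and the least $k$ for which a $t$-bounded one exists is denoted by $\chi_t(G)$. An event holds \emph{with high probability (whp)} if its probability tends to $1$ as $n\to\infty$.

Let $N_u$ count the independent $u$-sets in $\Gnh$, and let $\mu_u=\E N_u=\binom nu2^{-\binom u2}$. Define $\alpha_0$, $\alpha$ and $\theta$ by
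\[
\alpha_0=2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1,\qquad \alpha=\lfloor\alpha_0\rfloor,\qquad \mu_\alpha=n^\theta .
\]
For most $n$ the independence number equals $\alpha$ whp. Up to $o(1)$, the exponent $\theta$ is the fractional part of $\alpha_0$, so it sweeps repeatedly through $[0,1]$.

\paragraph{Some history.}
Grimmett and McDiarmid \cite{GM} found the order of magnitude of $\chi(\Gnh)$, Bollob\'as \cite{Bol} proved that it is whp asymptotic to $n/(2\log_2n)$, and Heckel \cite{H18} determined it up to $o(n/\ln^2n)$. As for the fluctuations, Shamir and Spencer \cite{SS} proved concentration on about $\sqrt n$ values, and Alon saved a factor $\ln n$ (see \cite{Scott}). In the other direction, Heckel \cite{H21} answered a question of Bollob\'as and Erd\H{o}s by showing that intervals which contain $\chi(\Gnh)$ whp must be longer than $n^{1/4-\eps}$ for infinitely many $n$. Heckel and Riordan \cite{HR} raised this to $n^{1/2-\eps}$. Both arguments compare different values of $n$, and neither gives a bound for a prescribed $n$.

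The work closest to ours is that of Heckel and Panagiotou \cite{HP}. Using the second moment method, they proved two-point concentration of $\chi_{\alpha-2}$ for the uniform random graph with $\lfloor\frac12\binom n2\rfloor$ edges. Let $\boldsymbol k_t$ be the least $k$ for which the expected number of $t$-bounded $k$-colourings of $\Gnh$ is at least $1$. They also proved that
\begin{equation}\label{eq:HP}
\chi_{\alpha-1}(\Gnh)=\boldsymbol k_{\alpha-1}+O(n^{0.99})\quad\text{whp, provided that }\mu_{\alpha-1}>n^{1.1}.
\end{equation}
More recently, Petkov \cite{Pet} carried out a related second moment calculation for the cochromatic number, uniformly in $\theta$. Yan \cite{Yan} proved a central limit theorem for $\chi(G_{n,p})$ in ranges where $p\to1$ so fast that the independence number is bounded.

\paragraph{The Zigzag Conjecture.}
An optimal colouring should use nearly all independent $\alpha$-sets, and their number varies by about $n^{\theta/2}$. It should also use $n^{1-o(1)}$ of the $n^{1+\theta+o(1)}$ independent $(\alpha-1)$-sets. A typical change in the number of these sets should therefore move the logarithm of the number of colourings by about $n^{(1-\theta)/2}$. Put
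\[
\lambda=\lambda(n)=\max\Big(\frac\theta2,\frac{1-\theta}2\Big).
\]
Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith conjectured that $\chi(\Gnh)$ lies whp in an interval of length $n^{\lambda+o(1)}$, and that for fixed $\eps>0$ it lies in any given interval of length $n^{\lambda-\eps}$ with probability $o(1)$; see \cite[\S1.3.1]{HR}. The predicted exponent zigzags between $1/4$ and $1/2$.

\paragraph{Results.}
Our main theorem confirms the conjecture with polylogarithmic precision.

\begin{theorem}\label{thm:zigzag}
There is a constant $C$ such that the following hold as $n\to\infty$.
\begin{enumerate}[a)]
\item Some sequence of intervals of length $n^\lambda\ln^Cn$ contains $\chi(\Gnh)$ whp.
\item For every sequence of intervals $I_n$ of length $n^\lambda/\ln^Cn$, we have $\Pb(\chi(\Gnh)\in I_n)\to0$.
\end{enumerate}
\end{theorem}

Next we sharpen \eqref{eq:HP} and remove its hypothesis. Heckel and Panagiotou observed that for $\theta$ below about $0.029$, the expected number of colourings is dominated by colourings with more disjoint $(\alpha-1)$-sets than the graph typically contains. We adjust the threshold accordingly. Let $m^*$ be the largest $m$ for which the expected number of families of $m$ disjoint independent $(\alpha-1)$-sets is at least $1$. Let $k^*$ be defined like $\boldsymbol k_{\alpha-1}$, but counting only colourings with at most $m^*$ classes of size $\alpha-1$.

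\begin{theorem}\label{thm:bounded}
With high probability,
\[
|\chi_{\alpha-1}(\Gnh)-k^*|\le n^{1-\theta}\ln^{10}n .
\]
If $\mu_{\alpha-1}\ge n^{1.05}$, then $k^*$ may be replaced by $\boldsymbol k_{\alpha-1}$. Moreover, Theorem~\ref{thm:zigzag} holds for $\chi_{\alpha-1}$ with $(1-\theta)/2$ in place of $\lambda$, provided in part b) that the stated length is at least $1$.
\end{theorem}

In part of the range we also obtain the Gaussian limit conjectured in \cite[\S1.3.2]{HR}.

\begin{theorem}\label{thm:clt}
Fix $\eps>0$. There is a function $k^\circ(n)$ such that, along the integers $n$ with $2/3+\eps\le\theta\le1-\eps$,
\[
\frac{2\log_2n}{(1-\theta)\sqrt{\mu_\alpha}}\,\big(\chi(\Gnh)-k^\circ(n)\big)\ \xrightarrow{\ d\ }\ N(0,1).
\]
\end{theorem}

For the other values of $n$ we determine neither the limit law nor the correct power of $\ln n$. We treat only $p=1/2$.

\paragraph{Outline.}
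Section~\ref{sec:general} introduces a partition function and states the general results about it. Section~\ref{sec:prelim} collects tools. Sections~\ref{sec:first} and~\ref{sec:second} contain the first and second moment arguments which link the partition function to the chromatic number. We bound its fluctuations in Section~\ref{sec:fluct} and deduce the three theorems in Section~\ref{sec:proofs}.

\section{Large packings and the general result}\label{sec:general}

From now on $G\sim\Gnh$, $n$ is large and $a=\alpha-1$. We treat $\chi_t$ for $t=\alpha$ and $t=a$ together, and set
\[
\Delta=\max(\mu_\alpha,n/\mu_\alpha)=n^{2\lambda}\ \text{ if }t=\alpha,\qquad \Delta=n/\mu_\alpha\ \text{ if }t=a .
\]
Asymptotic estimates are uniform in all parameters that are not declared fixed. The letters $c,C$ denote positive constants which may change between uses, and $(n)_v$ is the falling factorial.

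\subsection{Packings and profiles}

A \emph{packing} $\pi$ is an unordered family of disjoint non-empty subsets of $[n]$, each of size at most $\alpha$. Let $V(\pi)$ be its union and $F(\pi)$ the set of pairs lying inside one of its members. We call $\pi$ \emph{independent} if $F(\pi)$ contains no edge. A set of size $\alpha-i$ has \emph{deficit} $i$. The \emph{profile} $(k_i)_{i\ge0}$ of $\pi$ lists the number of members of each deficit. With $d_u=u!\,2^{\binom u2}$, the expected number of independent packings with a given profile covering $v$ vertices is $(n)_v/\prod_ik_i!\,d_{\alpha-i}^{k_i}$.

For partitions of $[n]$ into $k$ parts, the deficits sum to $D=\alpha k-n$, and this expectation equals
\begin{equation}\label{eq:profile}
\Gamma_k\prod_i\frac{\gamma_i^{k_i}}{k_i!},\qquad\text{where}\quad
\Gamma_k=\frac{n!\,(\alpha2^\alpha)^D}{d_\alpha^k},\quad
\gamma_i=\frac{(\alpha)_i}{\alpha^i}\,2^{-i(i+1)/2}.
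\end{equation}
A packing has \emph{type} $(j,m)$ if it has $j$ members of size $\alpha$ and $m$ of size $a$. It is \emph{large} if it has no other members. Let $A(z)=\sum_{2\le i<\alpha}\gamma_iz^i$ and $h=k-j-m$. By \eqref{eq:profile}, the expected number of $\alpha$-bounded $k$-colourings of type $(j,m)$ is at most
\begin{equation}\label{eq:Y}
Y_k(j,m):=\frac{\Gamma_k\,2^{-m}}{j!\,m!\,h!}\ \inf_{z>0}\frac{A(z)^h}{z^{D-m}} .
\end{equation}

\subsection{The partition function}

Let $X_{j,m}$ count the independent large packings of type $(j,m)$, and let $\beta_m=\E X_{0,m}$. Thus $m^*=\max\{m:\beta_m\ge1\}$. Put $j_1=\lfloor\min(\mu_\alpha\ln n,\,n/\ln^{3/2}n)\rfloor$ if $t=\alpha$, and $j_1=0$ if $t=a$. Put $m_1=\min(m^*,\lfloor0.12n/a\rfloor)$. The relevant types and numbers of colours are
\[
\cR=\{0,\dots,j_1\}\times\{0,\dots,m_1\},\qquad
\cK=\Big\{k\in\mathbb N:\Big|\frac nk-\alpha_0+1+\frac2{\ln2}\Big|\le\frac1{\sqrt{\ln n}}\Big\}.
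\]
For $k\in\cK$ define
\[
w_k(j,m)=\frac{Y_k(j,m)}{\E X_{j,m}},\qquad
W_k=\sum_{(j,m)\in\cR}w_k(j,m)X_{j,m},\qquad
K=\min\{k\in\cK:W_k\ge1\}.
\]
So $W_k$ counts the large packings that are actually independent in $G$, each weighted by roughly the expected number of ways to complete it to a $k$-colouring. We shall see that $K$ is well defined. Note that $W_k\ge Y_k(0,0)>0$, and that adding edges cannot increase $W_k$.

\subsection{The general result}

\begin{theorem}\label{thm:general}
With high probability, $K-2\le\chi_t(G)\le K+O(\ln^4n+n^{0.49}/\mu_\alpha)$.
\end{theorem}

The fluctuations of $K$ are those of $\ln W_k$, scaled by $\Theta(\ln^{-2}n)$. They are controlled by the following two propositions.

\begin{proposition}\label{prop:var}
If $\Delta\le n/\ln^{15}n$ and $k\in\cK$, then $\Var(\ln W_k)=O(\Delta\ln^{16}n)$.
\end{proposition}

\begin{proposition}\label{prop:anti}
If $\Delta\ge\ln^{50}n$, $k\in\cK$, and $J$ is an interval of length $\sqrt\Delta/\ln^{24}n$, then $\Pb(\ln W_k\in J)=o(1)$.
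\end{proposition}

In \cite{H18,HP}, a small probability obtained from the second moment is boosted by vertex exposure, which costs about $\sqrt n$ colours or more. We replace that step by a planting inequality whose cost is the overlap of two colourings. For Theorem~\ref{thm:general} we plant only the classes of size at most $\alpha-2$, and these overlap very little. Applied to large packings, the same inequality determines $\ln W_k$ up to roughly $\Delta$. That suffices to show that typical packings in two slightly different graphs share only about $\Delta$ sets, which yields Proposition~\ref{prop:var}. For Proposition~\ref{prop:anti} we destroy random large independent sets one at a time. This lowers $W_k$ considerably before it noticeably changes the distribution of the graph.

\section{Preliminaries}\label{sec:prelim}

\subsection{Independent sets}

Write $\mu_u(n')=\binom{n'}u2^{-\binom u2}$. Since $2^{(\alpha_0-1)/2}=en/(2\log_2n)$, Stirling's formula gives
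\begin{equation}\label{eq:dx}
\frac{d_x}{n^x}=\Theta(\sqrt x)\Big(\frac x{2\log_2n}\Big)^x2^{-x(\alpha_0-x)/2}\qquad(1\le x\le\alpha).
\end{equation}
In particular $\mu_\alpha=\Theta\big((n/\ln n)^{\alpha_0-\alpha}(\ln n)^{2/\ln2-1/2}\big)$. Hence
\[
\ln^2n\le\mu_\alpha\le n\ln^2n,\qquad \theta=\alpha_0-\alpha+O(\ln\ln n/\ln n).
\]
Also $\mu_{u-1}=\Theta(\mu_un/\ln n)$ for $u=\alpha+O(1)$.

Let $q_x=\binom\alpha x^2d_x/n^x$. For $x=\alpha-i\ge1$ we have $\binom\alpha x\le\alpha^{2xi/\alpha}$ and $x(i+1)\ge\alpha$, so \eqref{eq:dx} implies
\begin{equation}\label{eq:qx}
\log_2q_x\le-x(i+\theta)/2+o(x(i+1)).
\end{equation}
Thus $q_x\le n^{-3+o(1)}$ for $3\le x\le\alpha-3$. The remaining values satisfy
\[
q_1=\frac{\alpha^2}n,\quad q_2=O\Big(\frac{\ln^4n}{n^2}\Big),\quad
q_{\alpha-2}=O\Big(\frac{\ln^6n}{n^2\mu_\alpha}\Big),\quad
q_a\sim\frac{\alpha^2}{\mu_a}=O\Big(\frac{\ln^3n}{n\mu_\alpha}\Big),\quad q_\alpha\le\frac1{\mu_\alpha}.
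\]
As $0.85^{-\alpha}\le n^{0.469}$, it follows that
\begin{equation}\label{eq:Q}
\sum_{x=2}^{\alpha-2}q_x=O\Big(\frac{\ln^4n}{n^2}\Big),\qquad
Q:=\sum_{x=2}^{\alpha-2}0.85^{-x}q_x=O\Big(\frac{\ln^4n+n^{0.47}/\mu_\alpha}{n^2}\Big).
\end{equation}
Sorting pairs of $u$-sets by the size of their intersection gives $\Var N_u\le(1+o(1))\mu_u^2\sum_{x=2}^uq_x$ for $u\le\alpha$. Therefore
\begin{equation}\label{eq:varN}
\Var N_\alpha\le(1+o(1))\mu_\alpha,\qquad \Var N_a=O(\mu_a\ln^5n).
\end{equation}

\subsection{Overlaps}

A \emph{block} of two packings $\pi,\pi'$ is an intersection $S\cap S'$ with $S\in\pi$, $S'\in\pi'$ and $|S\cap S'|\ge2$. Let $B=B(\pi,\pi')$ be the number of blocks, and let $g=g(\pi,\pi')=|F(\pi)\cap F(\pi')|$. A block of size $x$ contributes $\binom x2$ to $g$.

\begin{lemma}\label{lem:overlap}
Let $\pi$ be a fixed packing. Let $\pi'=\{S'_1,S'_2,\dots\}$ be the image of a fixed packing inside an $n'$-set $U$ under a uniformly random permutation of $U$. Let $I$ be a set of \emph{positions} $(S,l)$ with $S\in\pi$, and let $x_{S,l}\in\{1,\dots,\alpha\}$, for $(S,l)\in I$, have sum $v\le n'$. Then
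\[
\Pb\big(|S\cap S'_l|=x_{S,l}\text{ for all }(S,l)\in I\big)\prod_I2^{\binom{x_{S,l}}2}\le\frac{n^v}{(n')_v}\prod_Iq_{x_{S,l}} .
\]
\end{lemma}

\begin{proof}
For an intersection of size $x$ there are at most $\binom\alpha x^2x!$ ways to choose it, its preimage, and the bijection between them. Consistent choices for all positions prescribe the permutation at $v$ points.
\end{proof}

Suppose that on an event $\cE$ there are exactly $b$ blocks, all of size at most $\alpha-2$, and they leave at least $0.85n$ vertices of $U$ uncovered. Summing the lemma over positions and sizes gives
\begin{equation}\label{eq:poisson}
\E[2^g;\cE]\le(|\pi||\pi'|Q)^b/b! .
\end{equation}
For larger overlaps we use
\begin{equation}\label{eq:psi}
n^v/(n)_v=\exp\big(n\psi(v/n)+O(\ln n)\big),\qquad \psi(s):=s+(1-s)\ln(1-s).
\end{equation}
On $[0,1]$ the function $\psi$ is convex, and $s^2/2\le\psi(s)\le s^2$.

\subsection{A planting inequality}

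The next lemma adapts the basic step in the proofs of the spread lemma \cite{ALWZ,FKNP}, which Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ} recast as a truncated second moment argument.

\begin{lemma}\label{lem:plant}
Let $\Pi$ be a family of packings, and let $Z(H)$ count those that are independent in a graph $H$. For $\pi\in\Pi$ fix $R(\pi)\subseteq F(\pi)$, and let $G^\pi$ be $G$ with all edges in $R(\pi)$ deleted. Let $\Omega$ be a set of pairs $(G,\pi)$ for which $\pi$ is independent in $G^\pi$. Then
\[
\Big(\sum_{\pi}2^{-|R(\pi)|}\,\Pb\big((G,\pi)\in\Omega\big)\Big)^2\le\sum_{\pi}2^{-|R(\pi)|}\,\E\big[Z(G^\pi);(G,\pi)\in\Omega\big].
\]
\end{lemma}

\begin{proof}
Let $\xi(H)$ be the sum of $2^{-|R(\pi)|}$ over the pairs $(G,\pi)\in\Omega$ with $G^\pi=H$. Given $H$ and $\pi$, there are at most $2^{|R(\pi)|}$ such $G$, and none unless $\pi$ is independent in $H$. So $\xi\le Z$. For a uniformly random $H$, the two sides of the claim are $(\E\xi)^2$ and $\E[\xi Z]$, and $(\E\xi)^2\le\E\xi^2\le\E[\xi Z]$.
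\end{proof}

\section{The first moment}\label{sec:first}

\subsection{Large packings}

Put $m_0=n/a^2$ and $\varphi(s)=\frac{\ln2}2\theta s-\psi(s)$.

\begin{lemma}\label{lem:beta}
\begin{enumerate}[a)]
\item For $m\le n/a$ we have $\ln\beta_m=n\varphi(am/n)+o(n)$. Also $am^*/n\le\theta\ln2+o(1)$.
\item We have $m^*/m_0\to\infty$, and $\ln\beta_\ell\ge\ell(m^*-\ell)/(2m_0)$ for $0\le\ell\le m^*$.
\item For $m^*-m_0\le\ell\le m^*+1$ we have $\mu_a(n-a\ell)=O((m^*)^2/\mu_a)$.
\item Whp every independent packing with members of size at most $t$ has a type $(j,m)$ with $j\le j_1$ and $m\le m^*+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\beta_m=(n)_{am}/(m!\,d_a^m)$, $n^a/d_a=n^{1+\theta+o(1)}$ and $\ln m!=m\ln n+o(n)$. So a) follows from \eqref{eq:psi} and $\psi(s)\ge s^2/2$.

Let $y(\ell)=\ln(\mu_a/\mu_a(n-a\ell))=-\sum_{0\le i<a}\ln(1-a\ell/(n-i))$. This function is convex with $y(0)=0$, and by a) we have $1/m_0\le y'\le4/m_0$ on $[0,m^*+1]$. Moreover,
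\begin{equation}\label{eq:betaratio}
\beta_{\ell+1}/\beta_\ell=\mu_ae^{-y(\ell)}/(\ell+1).
\end{equation}
Hence the second differences of $\ln\beta_\ell$ are at most $-1/m_0$. Together with $\beta_0=1\le\beta_{m^*}$ this gives the inequality in b).

Let $m=m^*+1$. By convexity $\sum_{\ell<m}y(\ell)\le my(m)/2$, so $0>\ln\beta_m\ge m(\ln(\mu_a/m)-y(m)/2)$. Thus $y(m)\ge2\ln(\mu_a/m)$, which tends to infinity. This gives $m^*/m_0\to\infty$ and $\mu_a(n-am)\le m^2/\mu_a$. Part c) follows from $y'\le4/m_0$.

For d), c) and \eqref{eq:betaratio} give $\beta_{m^*+2}=O(m^*/\mu_a)=o(1)$. If $t=\alpha$ and $j=j_1+1$, then $\E X_{j,0}\le(e\mu_\alpha/j)^j\exp(-\alpha^2\binom j2/n)=o(1)$.
\end{proof}

\subsection{Optimal profiles}

The description of optimal profiles by a tilted distribution of deficits comes from \cite{HR} and \cite[\S7]{HP}. We need it with the type held fixed. Let $T=1+2/\ln2-\theta$. For $k\in\cK$ we have $k\sim n/a$ and $D/k=T+o(1)\in[2.88,3.89]$.

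\begin{lemma}\label{lem:Y}
Let $k\in\cK$ and $(j,m)\in\cR$.
\begin{enumerate}[a)]
\item Increasing $j$, $m$ or $k$ by one multiplies $Y_k(j,m)$ by $\Theta(k/(j+1))$, $\Theta(k/(m+1))$ or $\exp((2/\ln2+o(1))\ln^2n)$, respectively.
\item $\ln Y_k(j,m)=\ln(\Gamma_k/k!)+O(k)=\frac{\ln2}2\big(\alpha_0-1-\frac2{\ln2}-\frac nk\big)n+O\big(\frac{n\ln\ln n}{\ln n}\big)$.
\item There is a profile of partitions of $[n]$ into $k$ parts, of type $(j,m)$ and with all deficits $O(\sqrt{\ln n})$, for which the expected number of colourings is $Y_k(j,m)e^{-O(\ln^2n)}$. If $i(v)$ is the deficit of the part containing $v$ in such a partition, then
\begin{equation}\label{eq:tail}
\frac1n\sum_vi(v)=T+o(1),\qquad\frac1n\sum_{v:\,i(v)\ge3}2^{i(v)-T}\le1.9 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $j=o(k)$ and $m\le(0.12+o(1))k$, the number $T'=(D-m)/h$ satisfies
\[
T'=T+(T-1)m/(k-m)+o(1)\in[T-o(1),\,T+0.4].
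\]
The infimum in \eqref{eq:Y} is attained at the $z$ for which the distribution $p_i=\gamma_iz^i/A(z)$, $i\ge2$, has mean $T'$. This mean increases with $z$, and $\gamma_i$ tends to $2^{-i(i+1)/2}$ from below, so $z=\Theta(1)$. The same is true after increasing $j$, $m$ or $k$ by one. By substituting each of two minimisers into the other expression, we see that the infimum changes by a factor $\Theta(1)$ in the first two cases and $e^{O(\alpha)}$ in the third. As $\Gamma_{k+1}/\Gamma_k=(\alpha2^\alpha)^\alpha/d_\alpha=2^{(1/2+o(1))\alpha^2}$, this proves a).

The first equality in b) follows from $z=\Theta(1)$. For the second, apply Stirling's formula, $n^\alpha/d_\alpha\sim n^\theta$ and $\alpha2^\alpha/n=\Theta(n/\ln n)$ to get
\[
\ln(\Gamma_k/k!)=-n+(\theta+D/k-1)k\ln n+O(k\ln\ln n).
\]

For c), let $k_i=\lfloor hp_i\rfloor$ for $i\ge4$. Determine the integers $k_2,k_3$ from $\sum_{i\ge2}k_i=h$ and $\sum_{i\ge2}ik_i=D-m$. They are within $O(\alpha^2)$ of $hp_2$ and $hp_3$, and so positive. The ratio of \eqref{eq:profile} to $Y_k(j,m)$ is
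\[
h!\prod_{i\ge2}\frac{p_i^{k_i}}{k_i!}=\exp\Big(-\sum_{i\ge2}k_i\ln\frac{k_i}{hp_i}+O(\ln^2n)\Big)\ge e^{-O(\ln^2n)}.
\]
Since $p_i\le2^{-i^2/2+O(i)}$, all deficits are $O(\sqrt{\ln n})$. The first part of \eqref{eq:tail} follows, as $\sum_vi(v)\sim\alpha D$.

For $i\ge3$ we have $2^ip_i\le zp_{i-1}$, so the second expression in \eqref{eq:tail} is at most $(1+o(1))z2^{-T}$. Write $z=2^{y+1/2}$. The limiting weights $z^i2^{-i(i+1)/2}$ are proportional to $2^{-(i-y)^2/2}$. By Poisson summation,
\[
\sum_{i\in\mathbb Z}2^{-(i-y)^2/2}=\sqrt{2\pi/\ln2}\,\Big(1+2\sum_{l\ge1}e^{-2\pi^2l^2/\ln2}\cos2\pi ly\Big),
\]
where $e^{-2\pi^2/\ln2}<10^{-12}$. Differentiating in $y$ shows that these weights on $\mathbb Z$ have mean at least $y-10^{-6}$. Restricting to $i\ge2$ increases the mean, so $z\le1.42\cdot2^{T'}$. Finally, $1.42\cdot2^{0.4}<1.88$.
\end{proof}

Part a) shows that increasing $j$ or $m$ by one multiplies $w_k(j,m)$ by
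\begin{equation}\label{eq:wratio}
\Theta\big(k/\mu_u(n-\alpha j-am)\big)=n^{O(1)},\qquad\text{with $u=\alpha$ or $u=a$, respectively.}
\end{equation}
It also shows that $\ln(W_{k+1}/W_k)=(2/\ln2+o(1))\ln^2n$ for every graph. By b), $W_k\ge Y_k(0,0)\ge1$ for the largest $\sqrt n$ elements of $\cK$, and $\E W_k=o(1)$ for the smallest $\sqrt n$. So $K$ is well defined, and whp it is at distance at least $\sqrt n-2$ from both ends of $\cK$. In that case
\begin{equation}\label{eq:K}
K=k-\Big(\frac{\ln2}2+o(1)\Big)\frac{\ln W_k}{\ln^2n}+O(1)\qquad\text{for all }k\in\cK .
\end{equation}
The next lemma explains the constant $0.12$ in the definition of $\cR$.

\begin{lemma}\label{lem:cutoff}
For each $k\in\cK$ there is an integer $\hat m_k\le0.117k$ such that $Y_k(0,m)\le n^{O(1)}Y_k(0,\hat m_k)$ for all $m\le k$, and $Y_k(j,m)\le e^{-ck}Y_k(0,\hat m_k)$ whenever $j\le j_1$ and $0.12n/a<m\le k-j$.
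\end{lemma}

\begin{proof}
Let $A_1(z)=z/2+A(z)$. Choose $z=\Theta(1)$ so that the distribution $\gamma_iz^i/A_1(z)$, $i\ge1$, has mean $D/k$, and let $\zeta$ be its mass at $1$. At $z=9.6$ the limiting weights are proportional to
\[
1,\ 2.4,\ 2.88,\ 1.728,\ 0.5184,\ 0.07776,\ 0.005832,\ \dots,
\]
where all further ratios are below $0.04$. Their sum exceeds $8.6$, and their first moment is below $24.5$, so their mean is below $2.85<D/k$. The mean increases with $z$ and the mass at $1$ decreases. Hence $\zeta<1/8.6<0.117$.

Let $\bar Y=\Gamma_kA_1(z)^k/(k!\,z^D)$. Using this $z$ in \eqref{eq:Y} gives
\[
Y_k(j,m)\le\bar Y\binom kjA_1(z)^{-j}\,\Pb(\mathrm{Bin}(k-j,\zeta)=m).
\]
For $j=0$ and the real value $m=\zeta k$, our $z$ is the exact minimiser. Rounding to $\hat m_k=\lfloor\zeta k\rfloor$ changes the infimum by a bounded factor, so $Y_k(0,\hat m_k)\ge\bar Yn^{-O(1)}$. Both claims follow, the second by Chernoff's bound and $j_1=o(k)$.
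\end{proof}

\subsection{Partial colourings}

The following estimate plays the role of the condition on partial colourings in \cite{HP}. It holds even for $m=m^*$, since it is only claimed for sets containing many vertices of deficit at least $2$.

\begin{lemma}\label{lem:partial}
Fix $\eta>0$, and take a partition as in Lemma~\ref{lem:Y}\,c). Let $S$ be a set of $sn\le(1-\eta)n$ vertices. For $v\in S$ let $i'(v)\ge i(v)$ be integers, at least $n/50$ of which are at least $2$. Then
\[
\Phi:=\frac{\ln2}{2n}\sum_{v\in S}(i'(v)+\theta-1)-\psi(s)\ge c(\eta)>0 .
\]
\end{lemma}

\begin{proof}
Suppose first that $s\le1/2$, and let $\kappa=am/n$. Only $o(n)$ vertices have deficit $0$, so
\[
\Phi\ge\varphi(s)+\tfrac{\ln2}2\max(1/50,\,s-\kappa)-o(1).
\]
By compactness it suffices to show that the right-hand side is positive at every limit point of $(\theta,\kappa,s)$. There Lemma~\ref{lem:beta} gives $\varphi(\kappa)\ge0$ and $\kappa\le\min(0.12,\theta\ln2)$. If $s\le\kappa$, then $\varphi(s)\ge0$ by concavity. For $s>\kappa$, consider the concave function $\varphi(s)+\frac{\ln2}2(s-\kappa)$. It is non-negative at $\kappa$. As $\kappa-\theta/2\le0.12(1-1/(2\ln2))<0.034$, its value at $1/2$ exceeds $0.466\cdot\frac{\ln2}2-\frac{1-\ln2}2>0$. So it is positive on $(\kappa,1/2]$.

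Now suppose that $r=1-s\in[\eta,1/2]$. The first part of \eqref{eq:tail} gives
\[
\Phi\ge-r\ln r-\frac{\ln2}{2n}\sum_{v\notin S}(i(v)-T)-o(1).
\]
Terms with $i(v)\le2$ in this sum are negative. Let $r'n$ be the number of other terms. By Jensen's inequality and \eqref{eq:tail},
\[
\frac{\ln2}n\sum_{v\notin S}(i(v)-T)\le r'\ln(1.9/r')\le r\ln(1.9/r).
\]
Hence $\Phi\ge\frac r2\ln\frac1{1.9r}-o(1)\ge\frac\eta2\ln\frac1{0.95}-o(1)$.
\end{proof}

\section{The second moment}\label{sec:second}

\subsection{Pairs of large packings}

Call $L$ \emph{admissible} for $(j,m)\in\cR$ if
\[
L\ge\ln^3n,\qquad\max(j,L)\le n/\ln^5n,\qquad j^2q_\alpha+(j+m)^2q_a\le L/\ln n .
\]
Every $L$ with $\Delta\ln^5n\le L\le n/\ln^5n$ is admissible for all types in $\cR$. Two large packings are \emph{close} if they have more than $m^*-m_0$ common members of size $a$. By Lemma~\ref{lem:beta}, if $L$ is admissible for $(j,m)$, then
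\begin{equation}\label{eq:free}
\mu_a(n-a\ell)=O(m^2/\mu_a)\le L/\ln^2n\qquad\text{for }m^*-m_0<\ell\le m .
\end{equation}

\begin{lemma}\label{lem:pairs}
Let $M$ be a fixed large packing of type $(j,m)\in\cR$, and let $M'$ be a uniformly random large packing of type $(j',m')\in\cR$. Let $L$ be admissible for both types.
\begin{enumerate}[a)]
\item $\E[2^g;\ B\ge L\text{ and $M,M'$ are not close}]\le e^{-L}$.
\item Suppose that $j=j'=0$ and $m\le m'$. Let $\cE$ be the event that $M,M'$ are close and at most $L$ members of $M'$ are disjoint from $V(M)$. Then $\E[2^g;\cE]\le(en)^L/\beta_{m'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) If $B\le m_0$, the factor $n^v/(n)_v$ in Lemma~\ref{lem:overlap} is at most $(1-\alpha/a^2)^{-\alpha B}\le C^B$. The sum of $q_x$ over all positions and their possible block sizes is at most
\[
jj'q_\alpha+(j+m)(j'+m')\sum_{x=2}^aq_x=O(L/\ln n).
\]
So the range $L\le B\le m_0$ contributes at most $\sum_{b\ge L}(CL/\ln n)^b/b!\le e^{-2L}$.

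If $B>m_0$, discard the sets of size $\alpha$. This lowers $g$ and $B$ by at most $(j+j')\alpha^2=o(m_0)$. The remaining packings have $\ell\le m^*-m_0$ common members and $b$ other blocks, where $\max(\ell,b)\ge m_0/3$. By symmetry, $M'$ contains $\ell$ given disjoint $a$-sets with probability $\binom{m'}\ell/(\beta_\ell2^{\ell\binom a2})$. Conditioning on this and applying \eqref{eq:poisson} to the other members, we see that the pair $(\ell,b)$ contributes at most
\[
e^{o(m_0)}H_\ell\,\frac{(n^2Q)^b}{b!},\qquad\text{where }H_\ell=\binom{m^*}\ell^2\Big/\beta_\ell .
\]
Here $n^2Q=o(m_0)$. For $\ell\le m_0$, \eqref{eq:betaratio} gives $H_\ell\le(e^4(m^*)^2/\mu_a)^\ell/\ell!$, and $(m^*)^2/\mu_a=O(n/\ln^3n)=o(m_0)$. If $s=\min(\ell,m^*-\ell)\ge m_0$, then Lemma~\ref{lem:beta}\,b) gives
\[
\ln H_\ell\le2s\ln(em^*/m_0)-sm^*/(4m_0)\le-m_0 .
\]
Thus each pair $(\ell,b)$ contributes at most $e^{-m_0+o(m_0)}$, and the total is at most $e^{-m_0/2}\le e^{-2L}$.

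b) Suppose there are $\ell>m^*-m_0$ common members. Put $r=m-\ell$ and $r'=m'-\ell$, so that $r\le r'<m_0$. There are at most $m^r/r!$ choices for the common members. The rest of $M'$ is a packing $M''$ of $r'$ sets in the other $n-a\ell$ vertices. Each choice therefore contributes to $\beta_{m'}\E[2^g;\cE]$ at most
\[
\frac{\mu_a(n-a\ell)^{r'}}{r'!}\ \E\big[2^{g(M,M'')};\cE''\big].
\]
Here $M''$ is uniformly random, and $\cE''$ is the event that it shares no member with $M$ and at least $r'-L$ of its members meet $V(M)$.

Apply Lemma~\ref{lem:overlap} to all non-empty intersections, including those of size $1$. They lie in $V(M)$, and $rr'(q_1/0.85+Q)\le2rr'/m_0$. As $r\le r'$ and $r<m_0$, the last expectation is at most
\[
\sum_{b\ge\max(0,\,r'-L)}\frac{(2rr'/m_0)^b}{b!}\le n^L(r/m_0)^re^{2r'}.
\]
By \eqref{eq:free} and $1\le m/m_0=O(\ln n)$, this value of $\ell$ contributes at most
\[
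n^L(em/m_0)^r\,\frac{(e^2L/\ln^2n)^{r'}}{r'!}\le n^L\frac{L^{r'}}{r'!}.
\]
Summing over $r'$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:Wlower}
Let $L$ be admissible for $(j,m)\in\cR$, and suppose that $j=0$ or $m\le m^*-m_0$. With probability at least $1-e^{-L/3}$, all $k\in\cK$ satisfy $W_k\ge Y_k(j,m)e^{-O(L\ln^2n)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Y}\,a) we may decrease $m$ so that $m\le m^*-L\ln n$. If close pairs of type $(j,m)$ exist, then $j=0$ and $m>m^*-m_0$. In that case $\beta_m\ge n^{3L}$ by Lemma~\ref{lem:beta}\,b), so the bound in Lemma~\ref{lem:pairs}\,b) is at most $e^{-L}$.

Let $\Pi$ be the family of large packings of type $(j,m)$. Let $Z_L$ count those in which fewer than $L$ members span an edge of $G$, and let $\cA=\{Z_L\le e^{-L}\E X_{j,m}\}$. We apply Lemma~\ref{lem:plant} with $R(M)=F(M)$. Let $\Omega$ consist of the pairs $(G,M)$ with $G\in\cA$; if $m>m^*-m_0$, we also require that $G-V(M)$ does not contain $\lceil L\rceil$ disjoint independent $a$-sets. By \eqref{eq:free}, this extra condition fails with probability at most $e^{-L}$.

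Consider a packing $M'$ counted by $Z(G^M)$, where $(G,M)\in\Omega$. If $B(M,M')<L$, then $M'$ is counted by $Z_L$. Otherwise the pair $(M,M')$ falls under part a) or part b) of Lemma~\ref{lem:pairs}. Any given $M'$ is independent in $G^M$ with probability $2^{g-|F(M')|}$. After dividing by $(\E X_{j,m})^2$, Lemma~\ref{lem:plant} therefore gives $\max(0,\Pb(\cA)-e^{-L})^2\le3e^{-L}$. So $\Pb(\cA)\le e^{-L/3}$.

From each packing counted by $Z_L$, delete the members that span an edge. This map is at most $e^{O(L\ln^2n)}$-to-one, and by \eqref{eq:wratio} it changes the weight by a factor $n^{O(L)}$. Hence $W_k\ge w_k(j,m)Z_Le^{-O(L\ln^2n)}$, which gives the claim outside $\cA$.
\end{proof}

Let $\hat Y_k=\max_{\cR}Y_k(j,m)$. We have $Y_k(j,m)\le n^jY_k(0,m)$ and $j_1\le\Delta\ln n$. So if $\Delta\le n/\ln^{10}n$, the lemma with $j=0$ and $L=\Delta\ln^5n$ gives
\begin{equation}\label{eq:typical}
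\Pb\big(W_k\ge\hat Y_k\exp(-\Delta\ln^8n)\big)=1-n^{-\omega(1)} .
\end{equation}

\subsection{Pairs of colourings with large overlap}

Fix $k\in\cK$ and $(j,m)\in\cR$. Let $\Pi$ now be the set of partitions with the profile from Lemma~\ref{lem:Y}\,c). As in \cite{H18,HP}, nearly identical pairs of partitions are counted separately from the others.

\begin{lemma}\label{lem:large}
Let $\pi\in\Pi$. The sum of $2^{-|F(\pi')\setminus F(\pi)|}$ over all $\pi'\in\Pi$ for which the blocks of size at most $\alpha-2$ cover at least $n/50$ vertices is at most $e^{O(\ln^2n)}$.
\end{lemma}

\begin{proof}
Call a block \emph{big} if it has more than $0.96\alpha$ vertices. Each part of $\pi$ or $\pi'$ contains at most one big block. Let $U$ be the set of vertices in no big block, and let $\eta>0$ be a small constant, chosen in Case 1.

\medskip\noindent\emph{Case 1: $|U|<\eta n$.}
We bound the sum over all such $\pi'\in\Pi$. Let $U_2$ be the union of the parts of $\pi$ without a big block, and let $U_1=U\setminus U_2$. Define $U_2',U_1'$ from $\pi'$ in the same way. Then $U_2$ and $U_2'$ consist of the same number $p$ of parts. The sum does not depend on $\pi$, and its terms are symmetric in $\pi$ and $\pi'$. At the cost of a factor $2$ we may therefore assume that $f_1:=|U_1|\le f_1':=|U_1'|$.

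Fix $f_1$, $f_1'$ and the profile of $\pi'$ on $U_2'$. There are $e^{O(\ln^2n)}$ choices for this profile, and it determines $p$ and $f=|U_2'|$. There are at most $k^p\le2^f$ choices for $U_2$, at most $n^{f_1}/f_1!$ for $U_1$, and then at most $2^{f_1'+f}$ for $U_1'\subseteq U$. The big blocks are now known. It remains to attach each vertex of $U_1'$ to a big block and to partition $U_2'$.

If a vertex of $U_1'$ is attached to a big block of size $x$, we get $x$ pairs of $F(\pi')\setminus F(\pi)$. All but at most $f_1$ of the big blocks are whole parts of $\pi$. By \eqref{eq:tail}, the sum of $2^{-x}$ over the big blocks is thus at most
\begin{equation}\label{eq:attach}
O(k2^{-\alpha})+f_12^{-0.96\alpha}\le\frac{C\ln n+f_1n^{-0.9}}{2n}.
\end{equation}

Next consider one part $S'\subseteq U_2'$, of size $u=\alpha-i$. Let $\bar f=\max(f,n^{0.99})$. The number of choices for $S'$ whose blocks with $\pi$ have sizes $x_1,\dots,x_b$, with sum $v$, is at most
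\[
\frac{\bar f^{\,u-v}}{(u-v)!}\prod_{l\le b}\bar f\alpha^{x_l-1}\le\frac{\bar f^{\,u}}{u!}\prod_{l\le b}\bar f^{\,1-x_l}\alpha^{2x_l-1}.
\]
Each choice has weight $2^{-\binom u2+\sum_l\binom{x_l}2}$, and $2^{x_l/2}\le n^{0.96}$ because no block is big. By \eqref{eq:dx} and $u\sim\alpha$, the total weight for $S'$ is at most
\[
\frac{\bar f^{\,u}}{d_u}\sum_{b\ge0}\Big(\sum_{2\le x\le0.96\alpha}\alpha\big(\alpha^22^{x/2}/\bar f\big)^{x-1}\Big)^b\le\frac{2\bar f^{\,u}}{d_u}\le\Big(\frac{3\bar f\,2^{i/2}}n\Big)^u .
\]
If $f\le n^{0.99}$, the last base is $o(1)$, since $i=O(\sqrt{\ln n})$. Otherwise, \eqref{eq:tail} and the inequality of arithmetic and geometric means bound the product of $2^{iu}$ over the parts in $U_2'$ by $(Cn/f)^f$. The product of the weights is then at most $(C\sqrt\eta)^f$. For small enough $\eta$, the partitions of $U_2'$ thus have total weight at most $4^{-f}$ in both situations.

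Multiplying these bounds, and summing the geometric series in $f_1'\ge f_1$ that comes from \eqref{eq:attach}, we find that Case 1 contributes at most
\[
e^{O(\ln^2n)}\sum_{f_1\le n}\frac{(C\ln n+f_1n^{-0.9})^{f_1}}{f_1!}=e^{O(\ln^2n)} .
\]

\medskip\noindent\emph{Case 2: $|U|\ge\eta n$.}
By Lemma~\ref{lem:Y}\,b), the expected number of colourings in $\Pi$ is at most $e^{o(n)}$. There are $e^{o(n)}$ choices for the sequence $(r_x)_{x\ge2}$, where $r_x$ is the number of blocks of size $x$. So it suffices to show that each sequence arising in this case contributes at most $e^{-cn}$ to $\E[2^g]$, for $\pi'$ uniform in $\Pi$.

Take some $\pi'$ realising the sequence. Let $S$ be the union of its blocks, and write $|S|=sn$. Use Lemma~\ref{lem:overlap}, \eqref{eq:psi}, and the bound $1/r!\le e^RR^{-r}$ with $R=k^2/n$. Since $\alpha R=o(n)$, the contribution is at most
\[
e^{n\psi(s)+o(n)}\prod_x\frac{(k^2q_x)^{r_x}}{r_x!}\le e^{n\psi(s)+o(n)}\prod_x(nq_x)^{r_x}.
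\]
For $x=\alpha-i$, \eqref{eq:qx} and $\log_2n\sim(x+i)/2$ give
\[
\log_2(nq_x)\le-\frac x2\Big(i+\theta-1-\frac ix-o(i+1)\Big).
\]
Let $i(v)$ denote deficits in $\pi'$. Put $i'(v)=\max(i(v),2)$ if the block of $v$ has size at most $\alpha-2$, and $i'(v)=i(v)$ for the other $v\in S$. If $v$ lies in a block of size $\alpha-i$, then $i\ge i'(v)$. For a big block, the last bracket is therefore at least $(1-o(1))i'(v)+\theta-1-o(1)$. For any other block, $i\ge0.04\alpha$ and $x\ge2$, so the bracket is at least $i'(v)+\theta-1+0.01\alpha$.

Let $v'$ be the number of vertices in blocks that are not big. As $\sum_{v\in S}i'(v)=O(n)$, the contribution is at most $\exp(-n\Phi-0.003\alpha v'+o(n))$, with $\Phi\ge-2$ defined as in Lemma~\ref{lem:partial}. If $v'\ge\eta n/2$, this is at most $e^{-n}$. Otherwise $s\le1-\eta/2$, and Lemma~\ref{lem:partial} gives $\Phi\ge c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec:generalproof}

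We split each partition as $\pi=M\cup\tau$, where $M$ consists of the parts of size $a$ or $\alpha$. Adding edges preserves the event $\{W_k\le y\}$. So for disjoint sets of pairs $F_1,F_2$,
\begin{equation}\label{eq:mono}
\Pb(W_k\le y,\ F_1\cup F_2\text{ has no edge})\le2^{-|F_2|}\,\Pb(W_k\le y,\ F_1\text{ has no edge}).
\end{equation}

\paragraph{The lower bound.}
Sum \eqref{eq:mono}, with $F_1=F(M)$ and $F_2=F(\tau)$, over the partitions into $k$ parts with type in $\cR$. This shows that the probability that $W_k\le n^{-2}$ and one of these partitions is a colouring is at most $\E[W_k;W_k\le n^{-2}]\le n^{-2}$. Whp this happens for no $k\in\cK$.

Now consider types with $j\le j_1$ and $m_1<m\le m^*$. If there are any, then $\theta\ge0.17$ by Lemma~\ref{lem:beta}\,a), so $L=n^{0.9}$ is admissible for $(0,\hat m_k)$. By Lemma~\ref{lem:Wlower}, whp $W_k\le n^{-2}$ holds only for those $k$ with $Y_k(0,\hat m_k)\le e^{ck/2}$, where $c$ is from Lemma~\ref{lem:cutoff}. For such $k$, the expected number of $k$-colourings of these types is at most $n^2e^{-ck/2}$.

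Whp $k=K-2$ lies in $\cK$ and satisfies $W_k\le n^{-2}$. Together with Lemma~\ref{lem:beta}\,d), this shows that whp there is no $t$-bounded $(K-2)$-colouring with $m\le m^*$. Suppose that $\chi_t\le K-3$. By splitting off single vertices we obtain a $t$-bounded $(K-3)$-colouring, and whp it has $m\le m^*+1$. Splitting off one more vertex, from a class of size $a$ if there is one, produces a colouring that we have just excluded.

\paragraph{The upper bound.}
Let $L_0=\ln^3n+n^{0.48}/\mu_\alpha$, so that $k^2Q=o(L_0)$ by \eqref{eq:Q}. Fix $k\in\cK$, $(j,m)\in\cR$ and $y\ge\exp(\ln^3n)$. We claim that the event
\[
\cA=\big\{W_k\le2y,\quad w_k(j,m)X_{j,m}\ge y/n^2,\quad\chi_t>k+\alpha L_0\big\}
\]
has probability $n^{-\omega(1)}$. This suffices. Indeed, $W_k\le e^{O(n\ln n)}$ always, so we can take a union bound over $k$, $(j,m)$ and dyadic values of $y$. It shows that whp $\chi_t\le k+\alpha L_0$ for all $k\in\cK$ with $W_k\ge\exp(\ln^3n)$, and in particular for $k=K+\lceil\ln n\rceil$.

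Apply Lemma~\ref{lem:plant} to $\Pi$, with $R(\pi)=F(\tau)$. Let $\Omega$ consist of the pairs $(G,\pi)$ for which $G\in\cA$ and $M$ is independent in $G$. By Lemma~\ref{lem:Y}\,c), for each $M$ the sum $\sum_\tau2^{-|F(\tau)|}$ lies between $w_k(j,m)e^{-O(\ln^2n)}$ and $w_k(j,m)$. Hence
\begin{equation}\label{eq:CS}
\Pb(\cA)^2y^2e^{-O(\ln^2n)}\le\sum_{\pi,\pi'\in\Pi}2^{-|F(\tau)|}\,\Pb\big(\cA,\ M\text{ independent in }G,\ \pi'\text{ independent in }G^\pi\big).
\end{equation}
Given $\pi$ and $\pi'=M'\cup\tau'$, let $M''$ consist of the members of $M'$ that contain no pair of $F(\tau)$, and let $\sigma=\pi'\setminus M''$. Every member of $M'\setminus M''$ has at least two vertices outside $V(M)$. So all blocks of $\pi$ and $\sigma$ have size at most $\alpha-2$.

Consider first the terms in which these blocks cover at least $n/50$ vertices. By \eqref{eq:mono} and Lemma~\ref{lem:large}, they sum to at most
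\[
e^{O(\ln^2n)}\,\E[w_k(j,m)X_{j,m};W_k\le2y]\le ye^{O(\ln^2n)}.
\]

Now consider a non-zero term of the other kind. On its event, every edge of $G$ inside a part of $\pi'$ lies in a block of $\pi$ and $\sigma$. Giving each vertex of these blocks its own colour shows that $\chi_t\le k+\alpha B(\pi,\sigma)$. So $B(\pi,\sigma)>L_0$. Moreover, $M''$ is independent in $G$, and $F(\sigma)\setminus F(\pi)$ contains no edge of $G$. By \eqref{eq:mono}, the probability in this term is at most
\begin{equation}\label{eq:split}
\Pb(W_k\le2y,\ M\text{ and }M''\text{ independent in }G)\cdot2^{-|F(\sigma)|+g(\pi,\sigma)} .
\end{equation}

Fix $\pi$, and fix $M''$ of type $(j-j',m-m')$. Count in two ways the pairs consisting of a partition in $\Pi$ and a large subpacking of this type. With Lemma~\ref{lem:Y}\,a), this shows that the completions $\sigma$ of $M''$ to a member of $\Pi$ satisfy
\begin{equation}\label{eq:complete}
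\sum_\sigma2^{-|F(\sigma)|}\le\binom j{j'}\binom m{m'}\frac{Y_k(j,m)}{\E X_{j-j',m-m'}}\le w_k(j-j',m-m')\frac{(Ck)^{j'+m'}}{j'!\,m'!}.
\end{equation}
Let $\sigma$ be a uniformly random completion; its ground set has at least $0.87n$ vertices. Let $\cE$ be the event that its blocks with $\pi$ have size at most $\alpha-2$, cover fewer than $n/50$ vertices and number more than $L_0$, and that each of its $j'+m'$ parts of size at least $a$ contains a block. Sum Lemma~\ref{lem:overlap} over the sets $I$ of positions which involve each of these $j'+m'$ parts. This gives
\begin{equation}\label{eq:smallover}
\E[2^g;\cE]\le e^{-L_0}\sum_I(eQ)^{|I|}\le e^{-L_0}(ekQ)^{j'+m'}\exp(ek^2Q).
\end{equation}
We combine \eqref{eq:split}--\eqref{eq:smallover} and sum over $\pi$ and $M''$. On $\{W_k\le2y\}$, both $w_k(j,m)X_{j,m}$ and $w_k(j-j',m-m')X_{j-j',m-m'}$ are at most $2y$. So the terms of the second kind sum to at most
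\[
4y^2e^{-L_0+ek^2Q}\sum_{j',m'\ge0}\frac{(Ck^2Q)^{j'+m'}}{j'!\,m'!}\le y^2e^{-L_0/2}.
\]
Now \eqref{eq:CS} gives $\Pb(\cA)^2\le e^{O(\ln^2n)}(1/y+e^{-L_0/2})=n^{-\omega(1)}$, as claimed.\qed

\section{Fluctuations of the partition function}\label{sec:fluct}

Fix $k\in\cK$ and let $f(G)=\ln W_k$. Let $\nu_G$ be the probability distribution which gives mass $w_k(j,m)/W_k$ to each independent large packing of type $(j,m)\in\cR$.

\subsection{Proof of Proposition~\ref{prop:var}}

We follow Chatterjee's principle \cite{Cha} that the variance is small if slight noise destroys the overlap of two samples. For a pair $e$, let $\nabla_ef(G)=f(G-e)-f(G+e)$. Obtain $G_\rho$ from $G$ by resampling each pair independently with probability $1-\rho$. For any function $f$ of the graph, the Fourier--Walsh expansion gives $\frac14\E[\nabla_ef(G)\nabla_ef(G_\rho)]=\sum_{S\ni e}\rho^{|S|-1}\hat f(S)^2$. Hence
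\begin{equation}\label{eq:variance}
\Var f=\frac14\int_0^1\sum_e\E[\nabla_ef(G)\,\nabla_ef(G_\rho)]\,d\rho .
\end{equation}

If $e$ is not an edge of $G$, then $\nabla_ef(G)=-\ln(1-x)$, where $x=\nu_G(e\in F(M))$. Deleting from $M$ the member that contains $e$ is an at most $e^{O(\ln^2n)}$-to-one map, and by \eqref{eq:wratio} it changes weights by a factor $n^{O(1)}$. So $1-x\ge e^{-O(\ln^2n)}$, and therefore $0\le\nabla_ef(G)\le Cx\ln^2n$. The product in \eqref{eq:variance} does not depend on the state of $e$ in either graph, and $e$ is absent from both with probability at least $1/4$. It follows that
\begin{equation}\label{eq:varoverlap}
\Var f\le C\ln^4n\int_0^1\E\,g(M,M')\,d\rho,
\end{equation}
where $M\sim\nu_G$ and $M'\sim\nu_{G_\rho}$ are sampled independently given the graphs.

Let $L=\lceil\Delta\ln^9n\rceil$. Both $L$ and $2L$ are admissible for all types. We claim that
\begin{equation}\label{eq:chaos}
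\Pb(B(M,M')\ge L)=n^{-\omega(1)}\qquad\text{if }1-\rho\ge\Delta\ln^{11}n/n .
\end{equation}
Since $g\le\min(\alpha^2B,\alpha n)$, this bounds the integral in \eqref{eq:varoverlap} by $O(\Delta\ln^{12}n)$ and proves the proposition.

Call a graph \emph{typical} if it satisfies the inequality in \eqref{eq:typical}. We may restrict to the event that $G$ and $G_\rho$ are typical. The probability that $G$ is typical and $M$ equals a given packing is at most $\exp(\Delta\ln^8n)$ divided by the number of large packings of that type. This estimate uses only the probability that the packing is independent, an event which is independent of $G_\rho-V(M)$. By Lemma~\ref{lem:beta}\,c), the probability that $G$ is typical, $M$ has more than $m^*-m_0$ members of size $a$, and $G_\rho-V(M)$ has $L$ disjoint independent $a$-sets is thus at most
\[
n^2\exp(\Delta\ln^8n)\,(C\Delta)^L/L!=n^{-\omega(1)} .
\]
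By symmetry, we may therefore ignore close pairs in which one of the packings has $L$ members of size $a$ that are disjoint from the union of the other.

Two given packings $M,M'$ are independent in $G$ and $G_\rho$, respectively, with probability $2^{-|F(M)|-|F(M')|}(1+\rho)^g$. So for any set $\cE$ of pairs of packings,
\[
\Pb\big((M,M')\in\cE,\ G\text{ and }G_\rho\text{ typical}\big)\le n^4\exp(2\Delta\ln^8n)\max\E_{\mathrm{unif}}[(1+\rho)^g;\cE].
\]
The maximum is over pairs of types in $\cR$, and $\E_{\mathrm{unif}}$ refers to a uniformly random pair of packings of these types. For the pairs with $B\ge L$ that are not close, this is $n^{-\omega(1)}$ by Lemma~\ref{lem:pairs}\,a).

For the remaining close pairs we have $g\ge(m^*-m_0)\binom a2\ge n$, so $(1+\rho)^g\le2^ge^{-(1-\rho)n/2}$. Discarding the sets of size $\alpha$ lowers $g$ by at most $2j_1\alpha^2$. Afterwards each packing has at most $L+\alpha j_1\le2L$ members disjoint from the union of the other. By Lemma~\ref{lem:pairs}\,b) and $\beta_{m'}\ge1$, the expectation over these pairs is at most
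\[
e^{-(1-\rho)n/2}\,2^{2j_1\alpha^2}(en)^{2L}\le e^{-L}.
\]
This proves \eqref{eq:chaos}.\qed

\subsection{Proof of Proposition~\ref{prop:anti}}

If $t=\alpha$ and $\mu_\alpha\ge\sqrt n\ln^9n$, let $u=\alpha$ and $s=\lfloor\mu_\alpha/\ln^{10}n\rfloor$. Otherwise let $u=a$ and $s=\lfloor n/\ln^{10}n\rfloor$. In both cases $s/\sqrt{\mu_u}\ge\sqrt\Delta/\ln^{19}n$. Call $G$ \emph{good} if $N_u\le\mu_u\ln n$ and a sample from $\nu_G$ has more than $s$ members of size $u$ with probability at least $1/2$.

\begin{lemma}\label{lem:good}
Whp $G$ is good.
\end{lemma}

\begin{proof}
The bound on $N_u$ follows from Markov's inequality. Let $(j,m)$ maximise $Y_k$ among the types in $\cR$ with at most $s$ sets of size $u$. By Markov's inequality again, whp these types contribute at most $n^3Y_k(j,m)$ to $W_k$.

If $u=\alpha$, compare with the type $(j+s,m)$. Here $\theta\ge1/2$, so $\varphi(0.13)>0.005$, and $m\le m^*-m_0$ by Lemma~\ref{lem:beta}\,a). If $u=a$, compare with the type $(0,m+s)$, noting that $j\le j_1\le n^{0.6}$. In either case the new type lies in $\cR$, and by Lemma~\ref{lem:Y}\,a) its value of $Y_k$ is at least $e^sY_k(j,m)$. Moreover, $L=s/\ln^3n$ is admissible for it. So Lemma~\ref{lem:Wlower} gives $W_k\ge e^{s/2}Y_k(j,m)$ whp, and the lemma follows.
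\end{proof}

The next construction reverses the planting of an independent set used by Heckel and Riordan \cite{HR}; here the number of vertices stays fixed. Let $G_0=G$. Obtain $G_{l+1}$ from $G_l$ by choosing an independent $u$-set $S$ uniformly at random and resampling the pairs inside it. If there is no such set, do nothing.

Suppose that a graph has density $N_u/\mu_u$ with respect to $\Gnh$. Then $S$ is uniform among all $u$-sets, and given $S$ the graph is $\Gnh$ conditioned on $S$ being independent. So one step turns this distribution into exactly $\Gnh$. The total variation distance between the two distributions is at most $\sqrt{\Var N_u}/\mu_u$. By \eqref{eq:varN} and induction, the distance between $G_l$ and $\Gnh$ is therefore $O(l\ln^{5/2}n/\sqrt{\mu_u})$. Put $r=\lfloor\sqrt{\mu_u}/\ln^3n\rfloor$ and fix $R\in\mathbb N$. Then this distance is $o(1)$ for all $l\le Rr$.

Each step only adds edges, so $\xi_l=\min(1,f(G_l)-f(G_{l+1}))$ lies in $[0,1]$. With probability at least $1/2$ the set $S$ receives an edge, and then $\xi_l\ge\nu_{G_l}(S\in M)$. If $G_l$ is good, averaging over $S$ gives
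\[
\E[\xi_l\mid G_l]\ge p:=\frac s{4\mu_u\ln n},\qquad\text{and so}\qquad\E[e^{-\xi_l}\mid G_l]\le e^{-p/2}.
\]
Hence over any $r$ consecutive steps, $\exp(-\sum_l\xi_l+\frac p2|\{l:G_l\text{ good}\}|)$ has expectation at most $1$. By Lemma~\ref{lem:good} and Markov's inequality, whp at least half of the graphs are good in each of the first $R$ stretches of $r$ steps. Also $rp=\Omega(\sqrt\Delta/\ln^{23}n)\to\infty$. So whp $f$ falls by at least $rp/8$ in each stretch, which exceeds the length of $J$.

Thus whp at most one of $f(G_0),f(G_r),\dots,f(G_{Rr})$ lies in $J$. Each does so with probability $\Pb(f(G)\in J)+o(1)$. Hence $\Pb(f(G)\in J)\le1/(R+1)+o(1)$, and $R$ was arbitrary.\qed

\section{Proof of Theorems~\ref{thm:zigzag}, \ref{thm:bounded} and~\ref{thm:clt}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:zigzag}}

We prove both parts with $C=31$, together with their analogues for $\chi_a$. Write $\chi'=\chi(G)$ if $t=\alpha$, and $\chi'=\chi_a(G)$ if $t=a$. Splitting vertices off oversized classes shows that $0\le\chi_\alpha-\chi\le N_{\alpha+1}$, and $\mu_{\alpha+1}=O(\ln^3n)$. So by Theorem~\ref{thm:general}, whp
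\begin{equation}\label{eq:final}
\chi'=K+O(\ln^4n+n^{-0.01}\sqrt\Delta).
\end{equation}

If $\Delta>n/\ln^{15}n$, part a) follows from the vertex exposure argument of \cite{SS}. Indeed, changing the edges at one vertex changes $\chi'$ by at most $1$, so whp $|\chi'-\E\chi'|\le\sqrt n\ln n$. Suppose then that $\Delta\le n/\ln^{15}n$. As $k$ runs through $\cK$, the mean $\E\ln W_k$ passes from negative values (by Jensen's inequality) to positive ones, in steps of size $O(\ln^2n)$. Choose $k^\circ\in\cK$ with $\E\ln W_{k^\circ}=O(\ln^2n)$. Proposition~\ref{prop:var}, Chebyshev's inequality, \eqref{eq:K} and \eqref{eq:final} give $|\chi'-k^\circ|\le\sqrt\Delta\ln^7n$ whp.

For b), let $I_n$ have length $\sqrt\Delta/\ln^{31}n\ge1$, and let $k$ be an element of $\cK$ nearest to $I_n$. If $\chi'\in I_n$ and \eqref{eq:final} holds, then $|K-k|=O(\sqrt\Delta/\ln^{27}n)$. If also \eqref{eq:K} holds, then $|\ln W_k|=O(\sqrt\Delta/\ln^{25}n)$. This has probability $o(1)$ by Proposition~\ref{prop:anti}.\qed

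\subsection{Proof of Theorem~\ref{thm:bounded}}

Only the statements about the location remain. Let $t=a$. We may assume that $\Delta\le n/\ln^{10}n$, as otherwise they are trivial.

By \eqref{eq:profile}, the expected number of $a$-bounded $k$-colourings is at most $2^k\Gamma_k/k!$. This bound increases with $k\le n$, and by Lemma~\ref{lem:Y}\,b) it is $o(1)$ at $k=\min\cK$. For $k\in\cK$, Lemmas~\ref{lem:Y}\,c) and~\ref{lem:cutoff} show that the expected number of such colourings with $m\le m^*$ is $\hat Y_ke^{O(\ln^2n)}$. Therefore $k^*\in\cK$ and $\ln\hat Y_{k^*}=O(\ln^2n)$. By \eqref{eq:typical} and Markov's inequality, whp $|\ln W_{k^*}|=O(\Delta\ln^8n)$. Now \eqref{eq:K} and Theorem~\ref{thm:general} give $\chi_a=k^*+O(\Delta\ln^6n)$ whp.

Finally, suppose that $\mu_a\ge n^{1.05}$. Consider the distribution on $i\ge1$ with weights proportional to $z^i2^{-i(i+1)/2}$ and mean $1+2/\ln2-x$, and let $\zeta_1(x)$ be its mass at $1$. Heckel and Panagiotou \cite[\S7.4]{HP} proved that $\frac{\ln2}2x\zeta_1(x)-\psi(\zeta_1(x))$ is bounded below by a positive constant for $x\in[0.04,1]$. The number $\zeta$ in the proof of Lemma~\ref{lem:cutoff} equals $\zeta_1(\alpha_0-\alpha)+o(1)$. So $\hat m_k\le m^*$ by Lemma~\ref{lem:beta}\,a). By Lemma~\ref{lem:cutoff}, the expected number of all $a$-bounded $k$-colourings is then also $\hat Y_ke^{O(\ln^2n)}$, and the argument above applies to $\boldsymbol k_a$.\qed

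\subsection{Proof of Theorem~\ref{thm:clt}}

Let $t=\alpha$ and $2/3+\eps\le\theta\le1-\eps$. In this range we can afford to average over the classes of size $a$ as well. Define
\[
w'_k(j)=\sum_{m\le m_1}\frac{Y_k(j,m)}{\E X_{j,0}},\qquad W'_k=\sum_{j\le j_1}w'_k(j)X_{j,0},\qquad K'=\min\{k\in\cK:W'_k\ge1\}.
\]
By Lemma~\ref{lem:Y}, \eqref{eq:K} holds for $K'$ and $W'_k$, and $w'_k(j+1)/w'_k(j)=n^{1-\theta+o(1)}$ for $j<j_1$.

\begin{lemma}\label{lem:Kprime}
Whp $\chi_\alpha=K'+O(n^{1/3})$.
\end{lemma}

\begin{proof}
We repeat Section~\ref{sec:generalproof} with $W_k'$ in place of $W_k$. Now $M$ consists of the parts of size $\alpha$, and $\tau$ of all the others. In the lower bound, the appeal to Lemma~\ref{lem:Wlower} is replaced by the trivial inequality $W'_k\ge Y_k(0,\hat m_k)$.

In the upper bound, given $j$, define $\Pi$ using the $m\le m_1$ that maximises $Y_k(j,m)$. Then $\sum_\tau2^{-|F(\tau)|}$ lies between $w'_k(j)e^{-O(\ln^2n)}$ and $w'_k(j)$. The bound \eqref{eq:complete} becomes $w'_k(j-j')(Ck)^{j'}/j'!$. Blocks of $\pi$ and $\sigma$ may now have size up to $a$. We replace the cut-off $n/50$ by $\delta n$, where $\delta=\eps/20$. As $\sigma$ covers $n-o(n)$ vertices, \eqref{eq:smallover} holds with $m'=0$ and with $Q$ replaced by
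\[
\sum_{x=2}^a(1-2\delta)^{-x}q_x\le n^{-1-\theta+\eps/2}.
\]
So we can take $L_0=n^{1/3-\eps/2}$.

We also need the conclusion of Lemma~\ref{lem:large} for all $\pi'$ whose blocks cover at least $\delta n$ vertices. The hypothesis of that lemma was used only to obtain $\Phi\ge c$ from Lemma~\ref{lem:partial}. If $\delta\le s\le0.15$, we now have $\Phi\ge\varphi(s)-o(1)\ge0.08\delta-o(1)$, because $\theta\ge2/3$. If $s>0.15$, then at least $n/50$ vertices of $S$ have $i(v)\ge2$, so Lemma~\ref{lem:partial} applies as before.
\end{proof}

As above, choose $k^\circ\in\cK$ such that $f=\ln W'_{k^\circ}$ has mean $O(\ln^2n)$. Let $f_0=f-(1-\theta)N_\alpha\ln n$. We show that
\begin{equation}\label{eq:f0}
\Var f_0=o(\mu_\alpha\ln^2n).
\end{equation}
Yan \cite{Yan} uses a similar comparison between the maximum size of a packing of cliques and the number of cliques.

Let $n_e=\nabla_eN_\alpha$ be the number of independent $\alpha$-sets of $G-e$ that contain $e$. We always have $0\le\nabla_ef\le\ln(1+n\,n_e)$, and so $|\nabla_ef_0|\le2n_e\ln n$. Call $e$ \emph{bad} if, in $G-e$, either $N_\alpha>j_1$ or some independent $\alpha$-set containing $e$ meets another independent $\alpha$-set. If $e$ is not bad, then $n_e\le1$ and $\nabla_ef=n_e\ln(1+n^{1-\theta+o(1)})$. Hence
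\[
|\nabla_ef_0|\le o(\ln n)\,n_e+2\ln n\cdot n_e\mathbf 1_{\{e\text{ bad}\}} .
\]
The bilinear form $(\phi,\phi')\mapsto\E[\phi(G)\phi'(G_\rho)]$ is positive semidefinite, monotone on non-negative functions, and at most $\E\phi^2$ on the diagonal. Applying \eqref{eq:variance} to $f_0$ and to $N_\alpha$ therefore gives
\[
\Var f_0\le o(\ln^2n)\Var N_\alpha+O(\ln^2n)\sum_e\E[n_e^2;e\text{ bad}].
\]
Let $P$ count the ordered pairs of distinct intersecting independent $\alpha$-sets of $G$. Conditioning on $e$ being a non-edge, we see that the last sum is at most $\alpha^2(2\E P+\E[N_\alpha;N_\alpha>j_1])$. Here
\[
\E P=O\Big(\mu_\alpha^2\sum_{x=1}^aq_x\Big)=O(\mu_\alpha n^{-\eps}\ln^2n),\qquad
\E[N_\alpha;N_\alpha>j_1]\le\frac{2\Var N_\alpha}{\mu_\alpha}=O(1).
\]
Together with \eqref{eq:varN}, this proves \eqref{eq:f0}.

By \eqref{eq:f0}, the analogue of \eqref{eq:K}, Lemma~\ref{lem:Kprime} and $\chi_\alpha-\chi\le N_{\alpha+1}$,
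\[
\frac{2\log_2n}{(1-\theta)\sqrt{\mu_\alpha}}\,(\chi-k^\circ)+\frac{N_\alpha-\mu_\alpha}{\sqrt{\mu_\alpha}}\longrightarrow0\quad\text{in probability}.
\]
Finally, $N_\alpha$ is a sum of indicators of decreasing events in a product space. The Stein--Chen bound for such sums \cite[Chapter~6]{JLR} says that its total variation distance from the Poisson distribution with mean $\mu_\alpha$ is at most $\Var N_\alpha/\mu_\alpha-1+2\cdot2^{-\binom\alpha2}$. This is $o(1)$ by \eqref{eq:varN}. Since $\mu_\alpha\to\infty$, the variable $(N_\alpha-\mu_\alpha)/\sqrt{\mu_\alpha}$ is asymptotically standard normal, and the theorem follows.\qed

\end{document}
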